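\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cer}{{\mathbb{S}^1}}
\newcommand{\sph}{{\mathbb{S}^2}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\SSi}{\mathrm{SS}}
\newcommand{\rsect}{\mathrm{R}\Gamma}
\newcommand{\Derb}{\mathsf{D}^{\mathrm{b}}}
\newcommand{\Kn}{\mathcal{K}}
\newcommand{\Tw}{\mathcal{T}}
\newcommand{\mo}{\mathopen}
\newcommand{\mc}{\mathclose}
\newcommand{\sui}{\medskip\noindent}

\begin{document}

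\begin{abstract}
We prove that a graded Legendrian knot in the cosphere bundle of the $2$-sphere, isotopic to a fiber, cannot be deformed into its reverse unless its front at some time is a point or has four singular points of Maslov level zero. This improves the bound $3$ in Guillermou's three cusps theorem to the sharp bound $2k+3$, where $k$ is the highest level of a cusp. It also shows that all the higher caustics of a point on a convex surface generically have at least four cusps.
\end{abstract}

\title{A graded four cusps theorem on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper gives a lower bound for the number of cusps of a prescribed Maslov level on fronts in the sphere. The bound strengthens both the three cusps theorem and the four cusps theorem. Its proof relies on the microlocal theory of sheaves.

Both theorems were conjectured by Arnol'd~\cite{A94,A96}. The first says that a generic Legendrian knot isotopic to a fiber of the projectivized cotangent bundle has a front with at least three cusps. Chekanov and Pushkar'~\cite{CP05} proved it in the plane, and Guillermou proved it on $\sph$ and $\mathbb{RP}^2$ (see \cite[Theorem~12.5]{G16} and \cite[Part~8]{G23}). The second, also proved in~\cite{CP05}, says that a generic Legendrian isotopy which turns a plane circle inside out goes through a front with at least four cusps. It extends to other surfaces by covering arguments~\cite{CS23}, but it fails on the sphere, where a circle can be everted through the equator. Both statements concern the total number of cusps.

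\smallskip

We count the cusps level by level. The radius of curvature of a cooriented front on the round sphere is an angle modulo $\pi$, which vanishes at the singular points. A \emph{grading} is a continuous real determination $\varphi$ of this angle, so that $\lfloor\varphi/\pi\rfloor$ is a Maslov potential. A singular point has \emph{level} $k$ if $\varphi=k\pi$ there. The \emph{reverse} of a graded knot has the opposite coorientation and the grading $-\varphi$. Our main result is Theorem~\ref{thm:main}, which has no genericity hypothesis:

\begin{quote}\em
Let $(\Lambda_t,\varphi_t)$ be a path of graded Legendrian knots isotopic to a fiber, going from a graded knot to its reverse, or from $\varphi<0$ to $\varphi>0$. Then some $\varphi_t$ vanishes identically or changes sign at least four times.
\end{quote}

This is a four cusps theorem on the sphere, and it contains the plane one (Remark~\ref{rem:plane}). It has two further consequences.

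A knot in $PT^*\sph$ lifts to a graded knot which is its own reverse. Taking the constant path, we find \emph{three cusps of level $0$}, whatever the other cusps are. Hence a generic front with a cusp of level $\pm k$ has \emph{at least $2k+3$ cusps}, and this is sharp for every $k\geq0$ (Theorem~\ref{thm:three}). Guillermou's theorem is the case $k=0$. For $k\geq1$ its statement adds nothing to the elementary bound $2k+1$.

The $k$-th caustic of a point on a surface is the locus of its $k$-th conjugate points. It is swept out by the cusps of level $k$ of the geodesic circles. On a convex surface the first caustic generically has at least four cusps, by a theorem attributed to Carath\'eodory (see~\cite{W18}). Arnol'd studied the higher caustics for small perturbations of the round sphere~\cite{A94}. The case of an arbitrary convex surface is stated as open by Bor and Tabachnikov~\cite[\S1.1]{BT23}. We prove \emph{the four cusps bound for every $k$ and every positively curved sphere}, and also for Finsler metrics whenever the caustic is defined (Theorem~\ref{thm:caustic}).

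\smallskip

Here is the idea of the proof. By~\cite{GKS12} a graded knot carries a simple sheaf $F$ with $\rsect(\sph;F)\simeq\CC$ and $\Hom(F,F[1])=0$. The heights at which the generator of $\rsect(\sph;F)$ appears, from below and from above, are spectral numbers in the style of~\cite{V92}. Their difference is continuous and changes sign under reversal. When it vanishes, some parallel is tangent to the front at two points. We restrict $F$ to circles close to this parallel. The projectors onto the summands of these restrictions yield step functions on the knot, and their jumps locate four points where $\varphi$ has alternating signs.

The strategy of selecting a moment of an eversion by a continuous invariant goes back to~\cite{CP05}. The sheaf framework is Guillermou's. From~\cite{G16} we take the decomposition of sheaves on a circle, the linked and conjugate points, and the use of duality and of a doubly tangent parallel. Our use of $\Hom(F,F[1])$ is the infinitesimal form of his Mayer--Vietoris regluing (see also~\cite[Part~8]{G23}). The main new point is that, on a circle passing above one tangency and below the other, the global class is an eigenvector of every endomorphism of $F$. This lets us treat all double tangencies, with no hypothesis on the other cusps and no analysis of monodromy.

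\smallskip

In Section~\ref{sec:sheaves} we collect the results on sheaves that we use. In Section~\ref{sec:knots} we define gradings and prove a smoothing lemma. In Sections~\ref{sec:adapted} and~\ref{sec:width} we attach a sheaf and a width to a graded knot. Sections~\ref{sec:MV} and~\ref{sec:double} contain the study of a double tangency. The main theorem is proved in Section~\ref{sec:proof} and applied in Section~\ref{sec:appl}.

\section{Microlocal sheaf theory}\label{sec:sheaves}

Our notation is that of~\cite{KS90}. A sheaf on a manifold $M$ is an object of $\Derb(\CC_M)$. It is \emph{constant} if it is pulled back from a point. We write $\DD$ for Verdier duality and $\dot\SSi(F)$ for the microsupport without the zero section. We identify a Legendrian submanifold $\Lambda$ of the cosphere bundle with the corresponding cone. The phrase ``$F$ is simple along $\Lambda$'' includes the equality $\dot\SSi(F)=\Lambda$.

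We use the bounds of~\cite[\S5.4]{KS90} for the microsupports of proper direct images and tensor products. We also use the microlocal Morse lemma from the same section: if $H$ is a sheaf on an interval and $\SSi(H)$ has no positive covector over $[t_0,t_1]$, then $\rsect([t_0,t_1];H)\to H_{t_0}$ is an isomorphism.

\subsubsection*{Simple sheaves}
Let $F$ be simple along $\Lambda$. Then $\mu hom(F,F)\simeq\CC_\Lambda$ outside the zero section. So an endomorphism $u$ of $F$ over an open set $W$ gives a locally constant function $u^\mu$ on the part of $\Lambda$ over $W$. It is the scalar by which $u$ acts on the microlocal stalks, and $u\mapsto u^\mu$ is an algebra morphism. If $u$ is the projector onto a summand $F'$, then $\dot\SSi(F')=\{u^\mu=1\}$ (see~\cite[\S5]{G16}).

A point $p\in\Lambda$ is \emph{regular} if $\Lambda\to M$ is an immersion at $p$, and \emph{singular} otherwise. Near a regular point, $\Lambda$ is the inner conormal of a closed domain $Z$ with smooth boundary, and $F\simeq\CC_Z[-m]$ microlocally at $p$. We call $m=m(p)$ the \emph{degree} of $F$ at $p$. Suppose that, over a coordinate rectangle, $\Lambda$ consists of this branch only and $\partial Z$ is the graph of a function. Then on this rectangle there is a distinguished triangle
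\begin{equation}\label{eq:local}
\CC_Z[-m]\to F\to E\xrightarrow{+1},\qquad\text{with $E$ constant.}
\end{equation}
This reduces to dimension one, for which see~\cite[Part~1, \S2]{G23}.

Let $M=\sph$ and let $\Lambda$ be a knot. Its front is \emph{generic} if its only singularities are ordinary cusps and transverse double points. In this case, if the stalks of $F$ off the front are finite dimensional, then $F$ is constructible. The sheaf $\DD F$ is then simple along the antipodal knot $\Lambda^a$, and dualizing~\eqref{eq:local} gives
\begin{equation}\label{eq:dualdeg}
m_{\DD F}(p^a)=-1-m_F(p).
\end{equation}

\subsubsection*{Transport}
We identify the cosphere bundle of the round sphere with
$$
Y=\{(x,n)\in\sph\times\sph;\ \langle x,n\rangle=0\}.
$$
Legendrian isotopies extend to contact isotopies. Hence the main result of~\cite{GKS12} gives the following statement (see also~\cite[\S12]{G16}).

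\begin{theorem}\label{thm:GKS}
Let $\Lambda_t$, $t\in I$, be a Legendrian isotopy of knots in $Y$ and let $F_0$ be simple along $\Lambda_0$. There is a sheaf $\mathcal F$ on $\sph\times I$, unique up to isomorphism, which restricts to $F_0$ at $t=0$ and satisfies
$$
\dot\SSi(\mathcal F)=\{(x,t;\lambda n,-\lambda\langle n,\partial_tx\rangle);\ (x,n)\in\Lambda_t,\ \lambda>0\}.
$$
It is simple, and its restriction $F_t$ at time $t$ is simple along $\Lambda_t$. The direct image of $\mathcal F$ on $I$ is constant, and $\RR\!\Hom(F_t,F_t)$ is independent of $t$. If $F_0$ has finite dimensional stalks off its front, so does $F_t$.
\end{theorem}

We call $F_t$ the \emph{transport} of $F_0$. Transport along the opposite path is the inverse operation.

\subsubsection*{Restriction to a circle}
Let $\varpi\colon\R\to\cer$ be the universal cover. A \emph{bar} is a sheaf $\varpi_*\CC_I[-j]$, where $I$ is a bounded interval with non-empty interior. It may wind several times around the circle. An embedded circle in $\sph$ is \emph{transverse} to a generic front if it avoids the cusps and double points and crosses the front transversally.

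\begin{proposition}[{\cite[Lemmas~3.2, 6.2, 8.1 and Proposition~8.4]{G16}}]\label{prop:circle}
Let $F$ be constructible and simple along a knot $\Lambda$ with generic front, and let $\ell$ be a transverse circle. Then $F|_\ell$ is simple, and restriction to $\ell$ preserves the degrees and the scalars $u^\mu$. The sheaf $F|_\ell$ is a finite direct sum of bars and shifted local systems. Each point of $\Lambda$ over $\ell$ is an end of exactly one bar. For any $h\in\End(F|_\ell)$, the function $h^\mu$ has the same value at the two ends of a bar.
\end{proposition}

The two ends of a bar are distinct points of $\Lambda$, said to be \emph{conjugate} on $\ell$. A closed end of $B=\varpi_*\CC_I[-j]$ has degree $j$ and an open end has degree $j+1$. Moreover,
\begin{equation}\label{eq:H0bar}
H^0(\ell;B)\neq0\iff
\begin{cases}\text{$I$ is closed and $j=0$, or}\\ \text{$I$ is open and $j=-1$.}\end{cases}
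\end{equation}
In both cases the two ends have degree $0$.

\section{Graded knots}\label{sec:knots}

Let $s\mapsto(x(s),n(s))$, $s\in\R/\Z$, parametrize a Legendrian knot $\Lambda\subset Y$, and set $\nu=x\times n$. There are functions $\alpha,\beta$ with no common zero such that
\begin{equation}\label{eq:frame}
x'=\alpha\nu,\qquad n'=\beta\nu,\qquad \nu'=-\alpha x-\beta n .
\end{equation}

\begin{definition}
A \emph{grading} of $\Lambda$ is a smooth function $\varphi\colon\Lambda\to\R$ such that $\beta+i\alpha=\rho e^{i\varphi}$ with $\rho$ real. We let $\Kn$ be the space of graded knots $L=(\Lambda,\varphi)$ with $\Lambda$ Legendrian isotopic to a fiber, endowed with the $C^\infty$ topology. The \emph{reverse} of $L$ is $L^a=(\Lambda^a,-\varphi)$, where $\Lambda^a$ is the image of $\Lambda$ by $(x,n)\mapsto(x,-n)$.
\end{definition}

A grading does not depend on the parametrization, is unique up to adding a multiple of $\pi$, and extends uniquely along isotopies. The singular points are given by $\varphi\in\pi\Z$. A knot with no regular point is a fiber. All our paths are smooth, and we reparametrize them when we concatenate.

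\begin{lemma}\label{lem:connected}
The space $\Kn$ is path connected. So is its subspace of graded knots with $\varphi>0$.
\end{lemma}
\begin{proof}
The geodesic flow $\Phi_t(x,n)=(x\cos t+n\sin t,\,-x\sin t+n\cos t)$ multiplies $\beta+i\alpha$ by $e^{it}$, so it adds $t$ to the grading. Since $\Phi_\pi$ sends fibers to fibers, all graded fibers lie in one path component. This proves the first assertion.

Given two knots with $\varphi>0$, join them by a path in $\Kn$. For $T$ large, the image of this path by $\Phi_T$ has positive gradings. Its ends are joined to the given knots by $\Phi_t$, $0\leq t\leq T$.
\end{proof}

We say that a function on a circle \emph{alternates} if it has signs $+,-,+,-$ at four points in cyclic order. Let $\Tw\subset\Kn$ be the set of graded knots such that $\varphi$ is not identically zero and does not alternate. Let $\Tw^\circ\subset\Tw$ be the set of those for which $\varphi$ has at most two zeros, counted with multiplicity. By Rolle's theorem $\Tw^\circ$ is open in $\Kn$. The next lemma will reduce the main theorem to the case of a generic path.

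\begin{lemma}\label{lem:smooth}
Let $L_t$, $t\in[0,1]$, be a path in $\Tw$. There is a smooth family $L_{t,\varepsilon}$, $0\leq\varepsilon\leq\varepsilon_0$, with $L_{t,0}=L_t$ and $L_{t,\varepsilon}\in\Tw^\circ$ for $\varepsilon>0$.
\end{lemma}
\begin{proof}
(i) Let $\psi_{t,\varepsilon}$ be the solution at time $\varepsilon$ of the heat equation on $\R/\Z$ with initial value $\varphi_t$. Sturm's theorem says that the number of zeros of a non-zero solution at a positive time, counted with multiplicity, is at most the initial number of sign changes (see~\cite{P33,An88}). Indeed, the number of sign changes does not increase, and a zero of order $d$ comes from $d$ simple zeros at slightly earlier times. Thus $\psi_{t,\varepsilon}$ has at most two zeros with multiplicity when $\varepsilon>0$. It remains to obtain closed curves.

\sui(ii) A smooth function $z=\beta+i\alpha\colon\R/\Z\to\CC\setminus\{0\}$ and an initial frame determine a solution $R=(x,n,\nu)\colon\R\to\mathrm{SO}(3)$ of~\eqref{eq:frame}. It gives a closed Legendrian immersion if $\mathrm{Hol}(z):=R(0)^{-1}R(1)$ is the identity. Fix $R(0)$ and identify $\mathfrak{so}(3)$ with $\R^3$. A variation of $z$ then gives
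$$
\delta R(1)\,R(1)^{-1}=\int_0^1(\delta\beta\;x-\delta\alpha\;n)\,ds .
$$
The variations supported in any given open interval yield all of $\R^3$. Otherwise some non-zero vector would be orthogonal to $x$ and $n$ on this interval. Then $\nu$ would be constant there, which forces $\alpha=\beta=0$.

\sui(iii) No $\varphi_t$ is identically zero. By (ii) and a partition of unity in $t$, we find finitely many functions $\zeta_j(s,t)$, supported in a compact subset $Q$ of $\{(s,t);\ \varphi_t(s)\neq0\}$, whose images by the differential of $\mathrm{Hol}$ span $\mathfrak{so}(3)$ for every $t$. The implicit function theorem gives smooth real functions $\lambda_j(t,\varepsilon)$, vanishing at $\varepsilon=0$, such that
$$
z_{t,\varepsilon}=\rho_te^{i\psi_{t,\varepsilon}}+\sum_j\lambda_j(t,\varepsilon)\,\zeta_j(\cdot,t)
$$
has trivial holonomy. With the initial frame of $L_t$ and for small $\varepsilon$, this defines an embedded graded knot $L_{t,\varepsilon}$ close to $L_t$. Its grading has no zero on $Q$ and equals $\psi_{t,\varepsilon}$ outside $Q$. We conclude by (i).
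\end{proof}

\section{The sheaf of a graded knot}\label{sec:adapted}

Let $(\Lambda_t,\varphi_t)$ be a path of graded knots and let $F_t$ be the transport of a simple sheaf, with degree $m_t$. The degree of a simple sheaf is a Maslov potential: its variation along a path is the Maslov index of the path (see~\cite[Proposition~7.5.6]{KS90} and~\cite[\S5]{STZ17}). We apply this to $\mathcal F$. Since $\varphi_t$ is the angle between the fiber and $\Lambda_t$ in the contact plane, we obtain that, at regular points,
\begin{equation}\label{eq:maslov}
m_t(p)+\lfloor\varphi_t(p)/\pi\rfloor\quad\text{is independent of $t$ and $p$.}
\end{equation}
The sign can be read on the geodesic flow through a fiber. This flow transports the constant sheaf on a closed disc ($m=0$ and $-\pi<\varphi<0$) to the constant sheaf on an open disc shifted by $[2]$ ($m=-1$ and $0<\varphi<\pi$).

\begin{definition}
Let $L=(\Lambda,\varphi)\in\Kn$, where $\Lambda$ is not a fiber. A sheaf $F$ is \emph{adapted} to $L$ if it is simple along $\Lambda$, has finite dimensional stalks off the front, satisfies $\rsect(\sph;F)\simeq\CC$, and has degree $m=-1-\lfloor\varphi/\pi\rfloor$ at the regular points.
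\end{definition}

For an adapted sheaf we have, at any regular point,
\begin{equation}\label{eq:sign}
m\geq0\iff\varphi<0,\qquad m<0\iff\varphi>0 .
\end{equation}

\begin{proposition}\label{prop:adapted}
Each $L\in\Kn$ which is not a fiber has an adapted sheaf $F_L$, unique up to isomorphism. These sheaves correspond to each other by transport, and $\Hom(F_L,F_L[1])=0$. If the front is generic, then $F_{L^a}\simeq\DD F_L$.
\end{proposition}
\begin{proof}
(i) By Theorem~\ref{thm:GKS} and~\eqref{eq:maslov}, transport preserves adapted sheaves. By Lemma~\ref{lem:connected}, it is enough to prove existence, uniqueness and the vanishing for one $L$. We take the inner conormal of a closed hemisphere $D$, with $\varphi=-\pi/2$. The sheaf $\CC_D$ is adapted and $\RR\!\Hom(\CC_D,\CC_D)\simeq\CC$.

\sui(ii) Let $F$ be adapted to this $L$. By~\eqref{eq:local} it is constant on $D$ and on $\sph\setminus D$, with finite dimensional stalks $A$ and $E$ respectively. The triangle~\eqref{eq:local} and the excision triangle for $\rsect(\sph;F)\to\rsect(D;F)$ give
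$$
\CC\to A\to E\xrightarrow{+1},\qquad \CC\to A\to E[-1]\xrightarrow{+1}.
$$
The two cones have the same total dimension, so the two morphisms $\CC\to A$ are both zero or both non-zero. In either case their cones are isomorphic. Thus $E\simeq E[-1]$. Since $E$ is bounded, we get $E=0$ and $F\simeq\CC_D$.

\sui(iii) If the front is generic, then $\DD F_L$ is adapted to $L^a$ by~\eqref{eq:dualdeg} and Verdier duality.
\end{proof}

\section{The width}\label{sec:width}

Let $q\colon\sph\to[-1,1]$ be the height function. Its critical points are the \emph{poles} and its regular levels are the \emph{parallels}. A point $(x,n)\in Y$, with $x$ not a pole, is \emph{upward} if $n$ is a positive multiple of $\nabla q$, and \emph{downward} if $n$ is a negative multiple.

Let $L\in\Kn$ not be a fiber and let $\sigma$ generate $H^0(\sph;F_L)$. We set
$$
a(L)=\inf\{c;\ \sigma|_{\{q\leq c\}}\neq0\},\qquad
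b(L)=\sup\{c;\ \sigma|_{\{q\geq c\}}\neq0\}.
$$
These numbers lie in $[-1,1]$. The \emph{width} of $L$ is $w(L)=b(L)-a(L)$.

\begin{lemma}\label{lem:cont}
The functions $a$ and $b$ are continuous.
\end{lemma}
\begin{proof}
Consider a path $L_t$ of knots which are not fibers, with $|\langle n,\partial_tx\rangle|\leq C$, and let $C'>C$. Let $\mathcal F$ be the sheaf of Theorem~\ref{thm:GKS}. A generator of $H^0(\sph\times I;\mathcal F)$ restricts to a generator $\sigma_t$ at each time.

We use coordinates $(c,t;\eta,\tau)$ on $T^*(\R\times I)$. The sheaf $G=\RR(q\times\mathrm{id})_*\mathcal F$ has microsupport in $\{|\tau|\leq C|\eta|\}$. Let $Z=\{c\leq c_0-C'(t-t_0)\}$. The non-zero covectors of $\SSi(\CC_Z)$ are positive multiples of $(-1,-C')$. Hence the direct image $H$ of $G\otimes\CC_Z$ on $I$ has microsupport in $\{\tau\leq0\}$.

By the Morse lemma, a global class of $H$ whose germ vanishes at $t_0$ has zero germ at every $t\geq t_0$. So, if $\sigma_{t_0}$ vanishes on $\{q\leq c_0\}$, then $\sigma_t$ vanishes on $\{q\leq c_0-C'(t-t_0)\}$. Applying this also to the opposite path, we get $|a(L_t)-a(L_{t_0})|\leq C'|t-t_0|$.

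In a Weinstein neighborhood, the knots close to a given one are $1$-jets of small functions. They are therefore joined to it by paths with small $C$. This proves the lemma for $a$. For $b$ we replace $q$ by $-q$.
\end{proof}

\begin{lemma}\label{lem:reverse}
If the front of $L$ is generic, then $b(L^a)=a(L)$ and $a(L^a)=b(L)$. In particular $w(L^a)=-w(L)$.
\end{lemma}
\begin{proof}
The class $\sigma$ vanishes on $\{q\leq c\}$ if and only if the map $H^0_c(\{q>c\};F_L)\to H^0(\sph;F_L)$ is non-zero. The transpose of this map is the restriction $H^0(\sph;\DD F_L)\to H^0(\{q>c\};\DD F_L)$. This gives the first equality. The second follows by exchanging $L$ and $L^a$.
\end{proof}

\begin{lemma}\label{lem:zero}
Assume that $a(L)=b(L)=c$, and that near each pole the front is empty or is a single regular branch. Then $-1<c<1$, and $\Lambda$ has an upward point and a downward point over $\{q=c\}$. For any $\delta>0$, the class $\sigma$ vanishes on $\{q\leq c-\delta\}$ and on $\{q\geq c+\delta\}$, but not on $\{|q-c|\leq\delta\}$.
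\end{lemma}
\begin{proof}
If $c=\pm1$, the germ of $\sigma$ is non-zero at one pole and zero at all other points. This is impossible, because the cohomology sheaf $H^0F_L$ is constant along some arc through this pole. Hence $-1<c<1$. By the Morse lemma, $\SSi(\RR q_*F_L)$ contains both half-lines over $c$. This gives the two points.

The two vanishing statements hold by definition. Suppose that $\sigma$ vanishes on $\{|q-c|\leq\delta\}$. By Mayer--Vietoris there is then a global class which equals $\sigma$ on $\{q\leq c+\delta\}$ and vanishes on $\{q\geq c-\delta\}$. Since $\sigma$ is non-zero on both sets, this class is not a multiple of $\sigma$, a contradiction.
\end{proof}

\section{Mayer--Vietoris}\label{sec:MV}

In this section and the next one, $\Lambda\subset Y$ is any Legendrian knot with generic front and $F$ is a sheaf such that
\begin{equation}\label{eq:rigid}
\text{$F$ is constructible, simple along $\Lambda$, and }\Hom(F,F[1])=0 .
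\end{equation}
Let $\ell$ be a transverse circle, bounding closed discs $U$ and $V$. We fix a decomposition of $F|_\ell$ as in Proposition~\ref{prop:circle}.

\begin{lemma}\label{lem:MV}
Any $h\in\End(F|_\ell)$ can be written $h=u|_\ell-v|_\ell$, where $u$ and $v$ are endomorphisms of $F$ defined near $U$ and near $V$. Define a function $f$ on the part of $\Lambda$ which is not over $\ell$, by $f=u^\mu$ over $U$ and $f=v^\mu$ over $V$.
\begin{itemize}
\item[(a)] The function $f$ is locally constant. At a point $p$ over $\ell$, its value on the side of $U$ minus its value on the side of $V$ is $h^\mu(p)$.
\item[(b)] If $h$ is the projector onto a shifted local system, then $f$ is constant. If $h$ is the projector onto a bar, then $f$ is constant on each of the two arcs of $\Lambda$ bounded by the ends of the bar, and the two values differ.
\item[(c)] The ends of a bar do not separate the ends of another bar in $\Lambda$.
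\end{itemize}
\end{lemma}
\begin{proof}
Choose open discs $U'\supset U$ and $V'\supset V$ whose intersection is an annulus in which the front is a product. On this annulus $F$ is the pull-back of $F|_\ell$. The Mayer--Vietoris sequence of $\RR\mathcal{H}om(F,F)$ therefore gives the exact sequence
$$
\End(F|_{U'})\oplus\End(F|_{V'})\to\End(F|_\ell)\to\Hom(F,F[1])=0 .
$$
This provides $u$ and $v$, and (a) follows. Since $\Lambda$ is a circle, (a) implies (b).

For (c), let $h$ be the projector onto the first bar, and let $p,p'$ be the ends of the second. Then $f$ has no jump at $p$ and $p'$, and its values there are $u^\mu(p)$ and $u^\mu(p')$. They are equal by Proposition~\ref{prop:circle}, so (b) gives the result.
\end{proof}

\section{Simple sheaves with a doubly tangent parallel}\label{sec:double}

\subsection{Hypotheses and notation}\label{sec:hyp}
We keep the hypothesis~\eqref{eq:rigid} and consider a parallel which contains no cusp or double point. We assume that it is transverse to the front except at the images of an upward point $p_0$ and a downward point $p_1$, where the contact is quadratic.

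We choose coordinates $(\theta,y)\in\cer\times\mo]-2,2\mc[$ near this parallel, where $y$ is an increasing affine function of $q$ vanishing on it. We can do so in such a way that the front consists of vertical segments and two parabolas
$$
y=k_i(\theta)=\pm\kappa(\theta-\theta_i)^2,\qquad i=0,1,
$$
with pairwise disjoint projections to $\cer$, the point $p_i$ lying over $(\theta_i,0)$. The two signs are independent.

We set $N=\cer\times[-1,1]$ and $\ell_\pm=\cer\times\{\pm1\}$. We denote by $U_\pm$ the closed disc below $\ell_\pm$ and by $V_\pm$ the closed disc above it. We let $P_i$ be the component of the part of $\Lambda$ over $N$ which contains $p_i$. Our last hypothesis is that there is a class $\sigma\in H^0(\sph;F)$ with
\begin{equation}\label{eq:sigma}
\sigma|_{U_-}=0,\qquad\sigma|_{V_+}=0,\qquad\sigma|_N\neq0,
\end{equation}
and that $\DD F$ also has such a class.

These hypotheses are preserved if we replace $y$ by $-y$, or $F$ by $\DD F$. Each of the two operations exchanges the roles of $p_0$ and $p_1$.

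Let $r\colon N\to\cer$ be the projection. We define sheaves on $\cer$ by
\begin{gather*}
F^N=\RR r_*(F|_N),\qquad F^\pm=F|_{\ell_\pm},\\
K_0=\RR r_!(F|_{N\setminus\ell_-}),\qquad K_1=\RR r_!(F|_{N\setminus\ell_+}).
\end{gather*}
They fit into the excision triangles
\begin{equation}\label{eq:triangles}
K_0\to F^N\to F^-\xrightarrow{+1},\qquad K_1\xrightarrow{\gamma}F^N\to F^+\xrightarrow{+1}.
\end{equation}
By~\eqref{eq:sigma}, the non-zero class $\sigma|_N\in H^0(\cer;F^N)$ comes from $H^0(\cer;K_0)$ and also from $H^0(\cer;K_1)$.

Finally we choose a smooth function $g\colon\cer\to[-1,1]$ equal to $1$ near $\{|k_0|\leq1\}$ and to $-1$ near $\{|k_1|\leq1\}$. Its graph $\ell$ is a transverse circle. Let $U$ and $V$ be the closed discs below and above $\ell$. Then $p_0$ lies over the interior of $U$ and $p_1$ over the interior of $V$.

\subsection{The global class as an eigenvector}

\begin{lemma}\label{lem:eigen}
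Set $J_0=\{-1<k_0\leq1\}$ and $J_1=\{-1\leq k_1<1\}$.
\begin{itemize}
\item[(a)] We have $K_i\simeq\CC_{J_i}[-m(p_i)]$, and the restriction $F^N\to F|_\ell$ is an isomorphism. In particular $\sigma|_\ell\neq0$.
\item[(b)] If $u$ is an endomorphism of $F$ near $U$, then $u(\sigma|_U)=u^\mu(p_0)\,\sigma|_U$. If $v$ is an endomorphism near $V$, then $v(\sigma|_V)=v^\mu(p_1)\,\sigma|_V$.
\item[(c)] If $u$ is an endomorphism of $F$ near $N$, then $u^\mu(p_0)=u^\mu(p_1)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) A constant sheaf on a half-closed interval has no compactly supported cohomology. The sheaf $F$ is constant on each fiber of $r$ which misses the parabolas. Near the parabolas we apply~\eqref{eq:local}, with $Z_0=\{y\geq k_0\}$ and $Z_1=\{y\leq k_1\}$.

The set $Z_0$ meets $\{\theta\}\times\mo]-1,1]$ in a non-empty compact interval if $\theta\in J_0$, and in a half-closed or empty interval otherwise. It always meets $\{\theta\}\times[-1,1\mc[$ in a half-closed or empty interval. The symmetric statements hold for $Z_1$. This gives the formulas for $K_0$ and $K_1$. By the choice of $g$ it also gives $\RR r_!(F|_{N\setminus\ell})=0$, which proves (a), and
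$$
\RR r_!(F|_{U\setminus U_-})\simeq K_0,\qquad \RR r_!(F|_{V\setminus V_+})\simeq K_1 .
$$

\sui(ii) An endomorphism $u$ defined near $U$ or near $N$ acts on $K_0$ by a scalar, since $\End(K_0)=\CC$. The stalk of $K_0$ at $\theta_0$ is the microlocal stalk of $F$ at $p_0$, so this scalar is $u^\mu(p_0)$. The same holds for $V$, $K_1$ and $p_1$.

Now $\sigma|_U$ comes from $H^0_c(U\setminus U_-;F)\simeq H^0(\cer;K_0)$, and likewise $\sigma|_V$ comes from $H^0(\cer;K_1)$. This proves (b). For (c), the non-zero class $\sigma|_N$ is an eigenvector of $u$ for both $u^\mu(p_0)$ and $u^\mu(p_1)$.
\end{proof}

In the language of~\cite{G16}, assertion (c) says that $p_0$ and $p_1$ are linked.

\begin{lemma}\label{lem:separate}
The sheaf $F|_\ell$ has a bar $O$ on which $\sigma|_\ell$ has a non-zero component, and whose ends have degree $0$ and separate $p_0$ from $p_1$ in $\Lambda$. There are also two regular points of degree $-1$ which separate $p_0$ from $p_1$.
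\end{lemma}
\begin{proof}
The projectors of the decomposition of $F|_\ell$ add up to the identity. So one of them, say $h$, satisfies $h(\sigma|_\ell)\neq0$. Let $O$ be its image, and let $u,v,f$ be given by Lemma~\ref{lem:MV}. By Lemma~\ref{lem:eigen}(b),
$$
h(\sigma|_\ell)=\bigl(f(p_0)-f(p_1)\bigr)\,\sigma|_\ell .
$$
Hence $f(p_0)\neq f(p_1)$. By Lemma~\ref{lem:MV}(b), the summand $O$ is a bar whose ends separate $p_0$ from $p_1$. They have degree $0$ by~\eqref{eq:H0bar}. The last assertion follows from the first one applied to $\DD F$, and from~\eqref{eq:dualdeg}.
\end{proof}

\subsection{The mixed case}
In this paragraph we assume that $m(p_0)\geq0>m(p_1)$. Since $H^0(\cer;K_i)\neq0$, Lemma~\ref{lem:eigen}(a) and~\eqref{eq:H0bar} show that $m(p_0)=0$ with $J_0$ closed, and that $m(p_1)=-1$ with $J_1$ open. Therefore $k_0\geq0$ and $k_1\geq0$. The four ends of $P_0$ and $P_1$ lie over $\ell_+$, and we have $K_1\simeq\CC_{J_1}[1]$.

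\begin{lemma}\label{lem:conj}
On $\ell_+$, the conjugate of an end of $P_1$ has degree $0$, and the conjugate of an end of $P_0$ has degree $-1$.
\end{lemma}
\begin{proof}
(i) The sheaf $F^N\simeq F|_\ell$ and its summand $O$ are constant near $\overline{J_1}$. The class $\sigma|_N$ comes from $K_1$, so the component $K_1\to O$ of $\gamma$ is non-zero. Since $\Hom(K_1,O)\simeq H^{-1}(J_1;O)$, the bar $O$ is concentrated in degree $-1$. By~\eqref{eq:H0bar} we have $O=\varpi_*\CC_I[1]$ with $I$ open.

Set $G=H^{-1}F^N$ and $G^+=H^{-1}F^+$. The morphism $\CC_{J_1}\to G$ is non-zero and $G$ is constant on $J_1$, so it is injective. Thus~\eqref{eq:triangles} gives $H^jF^+\simeq H^jF^N$ for $j\neq-1$, and an exact sequence
\begin{equation}\label{eq:G}
0\to\CC_{J_1}\to G\to G^+\to0 .
\end{equation}
Near an end of $J_1$, the sheaf $G^+$ is therefore the sum of a constant sheaf and of the constant sheaf of rank one on the closed half-line complementary to $J_1$. So the bar of $F^+$ which ends there is $\varpi_*\CC_{I'}[1]$, where $I'$ is closed at this end and leaves it in the direction opposite to $J_1$. We have to show that the other end of $I'$ is open.

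\sui(ii) We pull back to $\R$. The deck group makes $H^1_c(\R;\varpi^{-1}\CC_{J_1})$ and $H^1_c(\R;\varpi^{-1}\varpi_*\CC_I)$ free modules of rank one over $\CC[T,T^{-1}]$. Each lift of $J_1$ is contained in $I$ or disjoint from it. Our non-zero morphism $\CC_{J_1}\to\varpi_*\CC_I$ is a linear combination of the inclusions of the lifts contained in $I$. On $H^1_c$ it acts by the Laurent polynomial with the same coefficients, so it is injective.

Since $\varpi_*\CC_I$ is a summand of $G$, the map $H^1_c(\R;\varpi^{-1}\CC_{J_1})\to H^1_c(\R;\varpi^{-1}G)$ is injective too. By~\eqref{eq:G}, every compactly supported section of $\varpi^{-1}G^+$ lifts to $\varpi^{-1}G$.

\sui(iii) Suppose that $I'$ is compact. Then $\varpi^{-1}G^+$ has a section with support exactly $I'$. Let $\tilde s$ be a lift of it to $\varpi^{-1}G$. By (i), some lift $\tilde J$ of $J_1$ has one end in $I'$ and the other end outside $I'$. The morphism $G\to G^+$ is an isomorphism on the stalks at both ends. So the germ of $\tilde s$ is non-zero at one end of $\tilde J$ and zero at the other. This is impossible, because $\varpi^{-1}G$ is constant on the closure of $\tilde J$. Hence the other end of $I'$ is open, and it has degree $0$.

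\sui(iv) By~\eqref{eq:dualdeg}, the sheaf $\DD F$ is again in the mixed case, with the two parabolas exchanged. Its restriction to $\ell_+$ is $\DD(F^+)[1]$, which has the same conjugate pairs as $F^+$. So the second assertion is the first one for $\DD F$.
\end{proof}

\subsection{Four points with alternating degrees}

\begin{theorem}\label{thm:double}
Under the hypotheses of \S\ref{sec:hyp}, there are four regular points of $\Lambda$, in cyclic order, whose degrees are alternately $\geq0$ and $<0$.
\end{theorem}
\begin{proof}
(i) If $m(p_0)$ and $m(p_1)$ are both negative, or both non-negative, we take $p_0$, $p_1$ and one of the two pairs given by Lemma~\ref{lem:separate}. Otherwise, replacing $y$ by $-y$ if necessary, we are in the mixed case. From now on bars and conjugates are taken on $\ell_+$, and we write $\bar z$ for the conjugate of $z$.

\sui(ii) The complement of the interiors of $P_0$ and $P_1$ in $\Lambda$ consists of two closed arcs $A$ and $A'$. Let $z_0\in P_0$ and $z_1\in P_1$ be the ends of $A$.

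We apply Lemma~\ref{lem:MV} to the circle $\ell_+$, the discs $U_+$, $V_+$ and the projector onto any bar. Since $N\subset U_+$, Lemma~\ref{lem:eigen}(c) gives $f(p_0)=f(p_1)$. So the ends of a bar never separate $p_0$ from $p_1$. It follows that $\bar z_0$ and $\bar z_1$ belong to $A$.

Suppose that $\bar z_0\neq z_1$. Then $z_0,\bar z_0,\bar z_1,z_1$ are distinct, and by Lemma~\ref{lem:MV}(c) they appear in this order on $A$. By Lemma~\ref{lem:conj} their degrees are $0,-1,0,-1$, and we are done. The same argument applies to $A'$. It remains to exclude the case where the ends of $A$ are conjugate and the ends of $A'$ are conjugate.

\sui(iii) In this case let $h$ be the sum of the projectors onto these two bars, and let $u,v,f$ be given by Lemma~\ref{lem:MV}. The function $f$ jumps only at the four ends of $P_0$ and $P_1$, and these two arcs lie over $U_+$. After subtracting the same scalar from $u$ and $v$, we thus have $f=1$ on $P_0\cup P_1$ and $f=0$ on $A\cup A'$.

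Let $U'$ be an open disc slightly larger than $U_+$, bounded by a parallel. By constructibility, the algebra $\End(F|_{U'})$ is finite dimensional. The spectral projector of $u$ for the eigenvalue $1$ is a polynomial in $u$, and it has the same function $u^\mu$. Idempotents split in a bounded derived category~\cite{BS01}. We obtain a decomposition $F|_{U'}\simeq F'\oplus F''$ such that, over $U_+$, the set $\dot\SSi(F')$ is $P_0\cup P_1$ and $\dot\SSi(F'')$ is disjoint from $P_0\cup P_1$.

\sui(iv) The parabolas do not meet the disc $U_-$. Hence $F'$ is constant on $U_-$, and $F'|_{\ell_-}\simeq E_{\cer}$ for some complex of vector spaces $E$. The summand $F''$ does not contribute to $K_1$. Therefore the composition
$$
\CC_{J_1}[1]\simeq K_1\xrightarrow{\gamma}F^N\to F^-
$$
factors through the summand $E_\cer$ of $F^-$. This composition is non-zero, because $\gamma\neq0$ and $F^N\to F^-$ is an isomorphism over $J_1$. So it is given by a non-zero vector of $H^{-1}(E)$.

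Since $H^1_c(J_1;\CC)\to H^1(\cer;\CC)$ is an isomorphism, it follows that $H^0(\cer;K_1)\to H^0(\cer;F^-)$ is injective. But $\sigma|_N$ is the image of a non-zero element of $H^0(\cer;K_1)$. Hence $\sigma|_{\ell_-}\neq0$, which contradicts~\eqref{eq:sigma}.
\end{proof}

\section{Proof of the graded four cusps theorem}\label{sec:proof}

\begin{theorem}\label{thm:main}
Let $L_t=(\Lambda_t,\varphi_t)$, $t\in[0,1]$, be a path of graded Legendrian knots in the cosphere bundle of $\sph$, Legendrian isotopic to a fiber. Assume one of the following:
\begin{itemize}
\item[(a)] $L_1$ is the reverse of $L_0$,
\item[(b)] $\varphi_0<0$ and $\varphi_1>0$ everywhere.
\end{itemize}
Then there is a $t$ such that either $\varphi_t\equiv0$, in which case $\Lambda_t$ is a fiber, or $\varphi_t$ has signs $+,-,+,-$ at four points in cyclic order.
\end{theorem}
\begin{proof}
(i) Suppose on the contrary that the path lies in $\Tw$. In case (b), both $L_1$ and $L_0^a$ have positive gradings, so they are joined in $\Tw$ by Lemma~\ref{lem:connected}. We may therefore assume (a).

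\sui(ii) Lemma~\ref{lem:smooth}, applied to a constant path, joins $L_0$ within $\Tw$ to a point of the open set $\Tw^\circ$. By a further small deformation we reach a knot $L$ whose front is generic, avoids the poles and has no doubly tangent parallel. Lemmas~\ref{lem:zero} and~\ref{lem:reverse} give $w(L^a)=-w(L)\neq0$.

The set $\Tw$ is stable under reversal. So we have a path in $\Tw$ from $L$ to $L^a$, through $L_0$ and $L_0^a$. By Lemmas~\ref{lem:smooth} and~\ref{lem:cont}, we deduce a path in $\Tw^\circ$ whose ends have non-zero widths of opposite signs.

\sui(iii) These two properties survive a $C^\infty$-small perturbation of the path. By multijet transversality we may thus assume the following.
\begin{itemize}
\item[-] No knot of the path is a fiber. At each time the front is, near each pole, empty or a single regular branch.
\item[-] Whenever an upward point and a downward point lie over the same parallel, the front is generic and this parallel contains no cusp or double point. Moreover these are the only two tangencies with this parallel, and they are quadratic.
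\end{itemize}
Indeed, passing through a pole and having a doubly tangent parallel are conditions of codimension one on the knot. Each coincidence that we exclude imposes at least one more independent condition, and the fibers have infinite codimension.

\sui(iv) By Lemma~\ref{lem:cont}, some knot $L'$ of this path has $a(L')=b(L')=c$. By Lemma~\ref{lem:zero} and (iii), its front and the parallel $\{q=c\}$ satisfy the geometric hypotheses of \S\ref{sec:hyp}. The sheaf $F=F_{L'}$ satisfies~\eqref{eq:rigid} by Proposition~\ref{prop:adapted}, and~\eqref{eq:sigma} by Lemma~\ref{lem:zero}. By Lemma~\ref{lem:reverse} the reverse of $L'$ also has $a=b=c$, so $\DD F$ satisfies~\eqref{eq:sigma} as well.

Theorem~\ref{thm:double} and~\eqref{eq:sign} now show that the grading of $L'$ alternates. This contradicts $L'\in\Tw^\circ$.
\end{proof}

\begin{remark}\label{rem:plane}
Consider a generic eversion of a small circle inside an open disc of $\sph$. The winding number of the coorientation is preserved, so $\beta$ has the same sign at both ends of the path. Hence $\varphi_1\equiv-\varphi_0$ modulo $2\pi$, and some multiple $k\pi$ lies strictly between the constants $\varphi_0$ and $\varphi_1$. We apply case (b) to $\varphi_t-k\pi$, reversing time if needed. This recovers the four cusps theorem of~\cite{CP05}, with four cusps of the same level.
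\end{remark}

\section{Three cusps of level zero and higher caustics}\label{sec:appl}

\subsection{Knots in the projectivized cotangent bundle}
Let $\bar\Lambda\subset PT^*\sph$ be a Legendrian knot whose preimage $\Lambda\subset Y$ is Legendrian isotopic to a fiber. This holds in particular if $\bar\Lambda$ is Legendrian isotopic to a fiber of $PT^*\sph$.

We parametrize $\Lambda$ so that $s\mapsto s+\frac12$ is the involution $(x,n)\mapsto(x,-n)$. By~\eqref{eq:frame} this translation conjugates $\beta+i\alpha$. Since $\rho$ has constant sign, $\varphi(s+\frac12)+\varphi(s)$ is a constant in $2\pi\Z$ for any grading. So there is a unique grading with
\begin{equation}\label{eq:odd}
\varphi(s+\tfrac12)=-\varphi(s).
\end{equation}
For this grading $|\varphi|$ is a function on $\bar\Lambda$, and the singular points of $\bar\Lambda$ are given by $|\varphi|\in\pi\Z$.

\begin{theorem}\label{thm:three}
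Assume that $\bar\Lambda$ is not a fiber. Then it has at least three singular points of level $0$. If $\max|\varphi|>k\pi$ for an integer $k\geq0$, then it has at least $2k+3$ singular points. For each $k$ this bound is attained by a knot with generic front which is isotopic to a fiber.
\end{theorem}
\begin{proof}
(i) By~\eqref{eq:odd} the graded knot $(\Lambda,\varphi)$ is its own reverse. Theorem~\ref{thm:main}(a), applied to the constant path, gives four points at which $\varphi$ alternates. We add their translates by $\frac12$, and we let $s_0$ be one of the resulting points.

The cyclic sequence of the signs of $\varphi$ at these points has at least four changes. By~\eqref{eq:odd} the number of changes is twice the number between $s_0$ and $s_0+\frac12$, and the latter is odd. So it is at least three. Thus $\varphi$ has three zeros in $\mo]s_0,s_0+\frac12\mc[$, and they are distinct points of $\bar\Lambda$.

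\sui(ii) If $\max|\varphi|>k\pi$, then $|\varphi|$ takes each of the values $\pi,\dots,k\pi$ at least twice on the circle $\bar\Lambda$. This gives $2k$ more singular points.

\sui(iii) A small deltoid has three cusps, and shrinking it gives a Legendrian isotopy to a fiber. The birth of a swallowtail on a regular arc is a Legendrian isotopy which adds two cusps. It creates an arc on which $\lfloor\varphi/\pi\rfloor$ is raised or lowered by one, according to the side we choose. We start from an arc of the deltoid where $\varphi>0$ and raise the potential $k$ times, each time on the newest arc. We obtain $2k+3$ cusps and $\max|\varphi|>k\pi$.
\end{proof}

An isotopy starting from a fiber of $PT^*\mathbb{RP}^2$ lifts to $PT^*\sph$, so the theorem also holds on $\mathbb{RP}^2$.

\subsection{Caustics}
We endow $\sph$ with a smooth strongly convex Finsler metric, not necessarily reversible. We fix a point $x_0$ and an integer $k\geq1$. Let $t\mapsto x(s,t)$ be the unit speed geodesic leaving $x_0$ in the direction $s\in\cer$. We assume that each of these geodesics has a $k$-th conjugate point, and we denote its time by $T_k(s)$. For a Riemannian metric of positive curvature this holds for all $x_0$ and $k$, by Sturm comparison. The \emph{$k$-th caustic} of $x_0$ is the curve $s\mapsto x(s,T_k(s))$.

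\begin{theorem}\label{thm:caustic}
Either $T_k$ is constant and the $k$-th caustic is a point, or $T_k-t$ alternates for some $t$. In the second case $T_k$ has at least two local maxima and two local minima, and the $k$-th caustic has at least four singular points. If $T_k$ is a Morse function, they are ordinary cusps.
\end{theorem}
\begin{proof}
(i) Let $H(x,\xi)$ be the dual norm. Its Hamiltonian flow is homogeneous, so it induces a contact isotopy of $Y$. Let $(\Lambda_t,\varphi_t)$ be the image of the fiber over $x_0$, graded so that $\varphi_0=0$. The front of $\Lambda_t$ is $s\mapsto x(s,t)$. The conjugate times are the $t>0$ for which $\partial_sx=0$, that is, $\varphi_t(s)\in\pi\Z$.

\sui(ii) Consider a point where $\partial_sx=0$, so that $\alpha=0$ and $\beta\neq0$. Differentiating $\partial_tx=H_\xi$ gives $(\partial_t\alpha)\,\nu=H_{\xi\xi}\,\partial_s\xi$ there. Using the round metric we write $\xi=|\xi|\,n$, so that $\partial_s\xi=|\xi|\beta\nu$ modulo $n$. The form $H_{\xi\xi}$ is non-negative and its kernel is spanned by $n$. Hence
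$$
\partial_t\varphi=\frac{\partial_t\alpha}{\beta}=|\xi|\,H_{\xi\xi}(\nu,\nu)>0 .
$$
Thus $t\mapsto\varphi_t(s)$ crosses the multiples of $\pi$ only upwards. It follows that $T_k$ is smooth and that $\varphi_t(s)-k\pi$ has the sign of $t-T_k(s)$.

\sui(iii) We apply Theorem~\ref{thm:main}(b) to the path $(\Lambda_t,\varphi_t-k\pi)$ for $0\leq t\leq1+\max T_k$. We find a $t$ such that $t-T_k$ vanishes identically or alternates. In the second case $T_k$ has two local maxima above $t$ and two local minima below $t$.

The velocity of the caustic is $T_k'\,\partial_tx$, so its singular points are the critical points of $T_k$. At such a point its second derivative is $T_k''\,\partial_tx$, and its third derivative is $2T_k''(\partial_t\alpha)\nu$ modulo $\partial_tx$. Since $\langle n,\partial_tx\rangle>0$ and $\partial_t\alpha\neq0$, these two vectors are independent when $T_k''\neq0$. The singular point is then an ordinary cusp.
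\end{proof}

\end{document}
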